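\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{natbib}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{rk}{Remark}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gwce}{\mathrm{gwce}}
\newcommand{\bias}{\mathrm{bias}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\lin}{\mathrm{lin}}

\title{Optimal Recovery from Noisy Data beyond Hilbert Spaces:\\ Regularize, but for Which Norms?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
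\maketitle

\begin{abstract}
Regularization is known to be optimal, or nearly so, for linear inverse problems in Hilbert spaces. This article determines how far the phenomenon extends when the noise is Gaussian. The unknown lies in the unit ball of a Banach space $X$ and the error is measured in a Banach space $Z$, both infinite dimensional. It is proved that linear recovery maps are minimax up to a constant, uniformly over the observations and the quantity of interest, if and only if $X$ has type~2 and $Z$ has cotype~2. In that case, one regularization map does the job, and its parameter is found by equalizing biases. In particular, a single norm can serve for both the model and the error only if it is equivalent to a Hilbert norm. The converse is the main contribution. Its key step splits a norm of finite cotype into a Hilbertian part and a part that is small on Gaussian noise. The direct implication confirms conjectures of Neykov and of Javanmard and Zhang on projection estimators.
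\end{abstract}

\section{Introduction}

\subsection{Background on linear recovery}

Suppose that an object $f$ is known to belong to a model set $\cK$ and that it is observed through $y=\La f+e\in\bR^m$, where $\La$ is linear and $e$ is an error vector. The task is to estimate a linear quantity of interest $Qf$, with a guarantee valid for every $f\in\cK$. The most common procedure is regularization, which balances the data misfit against a quadratic penalty and returns an estimate that is linear in $y$.

In Hilbert spaces, this procedure is fully justified. When $\cK$ is a hyperellipsoid and $e$ is bounded in $\ell_2$, \citet{MM} showed that regularization has the smallest global worst-case error among all recovery maps. For approximability models, \citet{FL} identified the optimal parameter through a semidefinite program. One would like to know how much of the Hilbert structure is needed. For which models, and for which ways of measuring the error, can nonlinear methods be ignored?

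The question has received most attention for Gaussian $e$. Exact optimality is then lost even when $\cK$ is an interval, so one asks for optimality up to a constant. Positive answers are known in the following situations:
\begin{itemize}
\item linear functionals $Q$ and convex models \citep{Don};
\item ellipsoids with Euclidean error \citep{Pin,PWX};
\item orthosymmetric, quadratically convex models with direct observations and Euclidean error \citep{DLM};
\item arbitrary $\La$ and $Q$, up to logarithmic factors, when the model set and the polar of the error ball are described by quadratic matrix inequalities \citep{JNa,JNb}.
\end{itemize}
Negative answers are known for particular Sobolev and Besov classes \citep{Nem,DJ}. To our knowledge, no condition that is both necessary and sufficient has been available outside of diagonal settings.

\subsection{The specific problem}

Let $X$ and $Z$ be nonzero real Banach spaces. The model set is the closed unit ball $\cK=B_X$. The observation map $\La:X\to\bR^m$ is bounded and linear, and so is $Q:X\to Z$, which is assumed to have finite rank. The data are
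$$
y=\La f+g .
$$
Here and below, $g$ and $g'$ stand for independent standard Gaussian vectors of the appropriate dimension. The level and the correlations of the noise are absorbed in $\La$. A (strongly measurable) recovery map $\Delta:\bR^m\to Z$ is assessed through its global worst-case error
$$
\gwce(\Delta)=\sup_{f\in\cK}\ \bE\,\|Qf-\Delta(\La f+g)\| .
$$
With $\La$ and $Q$ understood, we write $\opt(\cK)$ for the infimum of $\gwce(\Delta)$ over all recovery maps and $\lin(\cK)$ for its infimum over the linear ones. The object of study is the smallest $\kappa=\kappa(X,Z)\in[1,\infty]$ such that
$$
\lin(B_X)\le\kappa\ \opt(B_X)\qquad\mbox{for all }m,\ \La,\ Q .
$$

Two classical constants govern the answer. We denote by $T_2(X)$ and $C_2(Z)$ the smallest numbers in $[0,\infty]$ such that, for all finite families $(x_j)$ in $X$ and $(z_j)$ in $Z$,
$$
\bE\Big\|\sum_j g_jx_j\Big\|\le T_2(X)\Big(\sum_j\|x_j\|^2\Big)^{1/2},
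\qquad
\Big(\sum_j\|z_j\|^2\Big)^{1/2}\le C_2(Z)\,\bE\Big\|\sum_j g_jz_j\Big\| .
$$
The space $X$ has type 2 if $T_2(X)<\infty$, and $Z$ has cotype 2 if $C_2(Z)<\infty$. These notions agree with the ones defined by random signs, see \citep[Chapter 9]{LT}.

\subsection{Main results}

\begin{thm}\label{ThmMain}
Let $X$ and $Z$ be infinite-dimensional Banach spaces. Then $\kappa(X,Z)<\infty$ if and only if $X$ has type 2 and $Z$ has cotype 2.
\end{thm}

The theorem is assembled from the four statements below.
\begin{enumerate}
\item[{\bf S.}] If $X$ has type 2 and $Z$ has cotype 2, then for every $\La$ and $Q$, some regularization map is optimal up to the factor $272\,T_2(X)\,C_2(Z)$.
\item[{\bf N1.}] If linear maps are near-optimal over all ellipsoids, then $Z$ has finite cotype.
\item[{\bf N2.}] Under the same assumption, $Z$ has in fact cotype 2.
\item[{\bf N3.}] If $\kappa(X,Z)<\infty$ and $Z$ is infinite dimensional with cotype 2, then $X$ has type 2.
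\end{enumerate}

For example, with a model in $L_p$ and an error in $L_q$, linear maps are always near-optimal exactly when $1\le q\le2\le p<\infty$. The same holds for Schatten classes. By the theorem of \citet{Kwa}, we also have, for infinite-dimensional $X$,
$$
\kappa(X,X)<\infty\iff X\mbox{ is isomorphic to a Hilbert space}.
$$
So the Hilbert framework is forced when a single norm is used, while two different norms allow for much more.

Item {\bf S} is the easier half. Bounding the minimax error from below with a Gaussian prior is an idea of \citet{Pin}, carried over to general $\La$, $Q$, and error norms by \citet{JNa,JNb}. We follow this route, and the additional point is that type and cotype are the only losses. For bodies of type 2 with direct observations and Euclidean error, \citet{Ney} obtained near-optimal estimators with logarithmic losses. He conjectured that projection estimators need lose only a power of the type constant. Corollary~\ref{CorProj} confirms this.

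Items {\bf N1}--{\bf N3} form the converse, which we believe to be new. They must rule out every linear map, including those with values outside the range of $Q$, and they must do so in spaces with no coordinates or symmetries. Item {\bf N1} marks a difference with deterministic errors, for which linear maps are optimal as soon as $Z=\ell_\infty^k$ \citep[Chapter 4]{NW}. Item {\bf N2} is the most delicate one. It conditions a Gaussian vector on log-concave cells and then applies Caffarelli's contraction theorem. We borrow this device from the work of \citet{HST} on Talagrand's convexity problem, although none of their results is used.

For exact data, the counterpart of item {\bf S} is the extension theorem of \citet{Mau}. Its converse was investigated by \citet{MiP} and \citet{CN}, and it is not addressed here. We also stress two limitations. Theorem~\ref{ThmMain} concerns all pairs $(\La,Q)$ at once, so linear maps may still do well on an individual problem. Moreover, the parameter in item {\bf S} comes from a fixed-point argument, and we do not claim an efficient way to compute it.

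Section~\ref{SecTech} collects the tools. Section~\ref{SecSuf} proves item {\bf S} and Section~\ref{SecNec} proves items {\bf N1}--{\bf N3}. An appendix treats approximability models and finite-dimensional spaces.

\section{Technical Preparation}\label{SecTech}

This section lists the published results on which we rely and then shows that near-optimality passes to subspaces. Euclidean norms are written $|\cdot|$. For a linear map $v$ from $\bR^n$ into a normed space, we set $\ell(v)=\bE\|vg\|$.\subsection{Gaussian vectors and Banach spaces}

Parts (a) and (b) below are standard, see \citep[Chapter 3]{LT}, with (b) coming from Gaussian isoperimetry. Part (c) combines the Gaussian Poincar\'e inequality and the Maurey--Pisier inequality \citep[Theorem 2.2]{Pis86}. Part (d) is due to \citet{Caf}.

\begin{thm}\label{ThmGauss}
Let $v$ be a linear map from $\bR^n$ into a normed space.
\begin{enumerate}
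\item[(a)] If $AA^*\preceq BB^*$, then $\ell(vA)\le\ell(vB)$.
\item[(b)] If $\bP(\|vg\|>t)\le1/2$, then $\ell(v)\le2t$.
\item[(c)] If $\psi:\bR^n\to\bR^n$ is Lipschitz with Jacobian matrix $D\psi$, then
$$
{\rm Cov}(\psi(g))\preceq\bE[D\psi(g)D\psi(g)^*],
\qquad
\bE\|v(\psi(g)-\bE\psi(g))\|\le\frac\pi2\,\bE\|vD\psi(g)g'\| .
$$
\item[(d)] A probability measure with a positive log-concave density relative to the standard Gaussian measure is the law of $F(g)$, where $F$ is a 1-Lipschitz gradient of a convex function. In particular, $DF$ is symmetric and $0\preceq DF\preceq\Id$ almost everywhere.
\end{enumerate}
\end{thm}

We say that $Z$ contains a normed space $E$ if there is a linear map $J:E\to Z$ with $\|x\|\le\|Jx\|\le2\|x\|$ for all $x\in E$. The three parts of the next statement are due to \citet{Dvo}, \citet{MaP}, and \citet{Pis82}, respectively. See also \citep{Pis89} for the Gaussian form of (c).

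\begin{thm}\label{ThmBanach}
\begin{enumerate}
\item[(a)] An infinite-dimensional Banach space contains $\ell_2^n$ for every $n$.
\item[(b)] If $Z$ fails to contain $\ell_\infty^k$ for some $k$, then it has finite cotype: there are $2\le q<\infty$ and $C_q<\infty$ such that $(\sum_j\|z_j\|^q)^{1/q}\le C_q\,\bE\|\sum_j\eps_jz_j\|$ for all finite families, the $\eps_j$ being independent random signs.
\item[(c)] If $X$ fails to contain $\ell_1^k$ for some $k$, then the projections $\phi\mapsto\sum_{j=1}^ng_j\,\bE[g_j\phi(g)]$ on the Gaussian spaces $L_2(\bR^n;X)$ have norms bounded by a constant $K(X)$ independent of $n$.
\end{enumerate}
\end{thm}

Finite cotype is used only through one consequence. If $\zeta_1,\dots,\zeta_N$ are independent, identically distributed, centered random vectors in $Z$, then H\"older's inequality and symmetrization give
\begin{equation}\label{EqCot}
N^{1/q}\,\bE\|\zeta_1\|\le C_q\,\bE\Big\|\sum_i\eps_i\zeta_i\Big\|\le2C_q\,\bE\Big\|\sum_i\zeta_i\Big\| .
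\end{equation}

\subsection{Recovery maps and subspaces}

Let $\cK$ be a bounded, symmetric, convex model set. For a linear map $\Delta$, put $\bias(\Delta)=\sup_{f\in\cK}\|Qf-\Delta\La f\|$. The symmetry of $g$ and the triangle inequality yield
\begin{equation}\label{EqLin}
\max\{\bias(\Delta),\ell(\Delta)\}\le\gwce(\Delta)\le\bias(\Delta)+\ell(\Delta).
\end{equation}
In the definition of $\opt(\cK)$, it is enough to consider bounded maps, because replacing by $0$ any value of norm larger than $2\sup_{f\in\cK}\|Qf\|$ does not increase the error. Given such a map $\Delta$ and $s\ge1$, Jensen's inequality applied to $y\mapsto s\,\bE\,\Delta(y/s+\sqrt{1-s^{-2}}\,g')$ shows that
\begin{equation}\label{EqScale}
\opt(s\cK)\le s\,\opt(\cK).
\end{equation}

\begin{prop}\label{PropSub}
If $E\neq\{0\}$ is a finite-dimensional subspace of $X$, then $\kappa(E,Z)\le4\kappa(X,Z)$. If $X$ is infinite dimensional and $\kappa(X,Z)<\infty$, then, with $\kappa'=8\kappa(X,Z)$,
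\begin{equation}\label{EqEll}
\lin(\cK)\le\kappa'\,\opt(\cK)\quad\mbox{for all centered ellipsoids $\cK\subset\bR^n$, all $n$, all $\La$, all $Q:\bR^n\to Z$.}
\end{equation}
\end{prop}

\begin{proof}
Consider $\La_0:E\to\bR^m$ and $Q_0:E\to Z$. Let $P$ be a bounded projection of $X$ onto $E$. Choose $\phi_1,\dots,\phi_k\in B_{X^*}$ with $\|h\|\le\frac43\max_i|\phi_i(h)|$ on $E$, and put $\Psi f=(\phi_i(f-Pf))_{i\le k}$. For $\sigma>0$, define a problem on $B_X$ by
$$
\La f=(\La_0Pf,\ \Psi f/\sigma),\qquad Q=Q_0P .
$$
We write $y=(y^{(1)},y^{(2)})$ and $g=(g^{(1)},g^{(2)})$ accordingly. When $f\in E$, the block $y^{(2)}$ is pure noise, so Jensen's inequality gives $\lin(B_E)\le\lin(B_X)$.

To bound $\opt(B_X)$, fix a finite subset of $B_X$ whose image under $\Psi$ is a $\sigma$-net of $\Psi(B_X)$. Let $f'$ minimize $|y^{(2)}-\Psi f'/\sigma|$ over this subset. Then $|\Psi(f-f')|\le\sigma(1+2|g^{(2)}|)$. Outside an event whose probability tends to $0$ with $\sigma$, the element $h=P(f-f')$ thus satisfies
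$$
\|h\|\le\tfrac43\big(\|f-f'\|+|\Psi(f-f')|\big)\le4 .
$$
Given a bounded recovery map $\Delta_0$ for the model $4B_E$, set $\Delta(y)=Qf'+\Delta_0(y^{(1)}-\La_0Pf')$. Its error is $Q_0h-\Delta_0(\La_0h+g^{(1)})$. This is bounded uniformly in $f$ and $\sigma$, and $h$ is independent of $g^{(1)}$. Hence $\limsup_{\sigma\to0}\opt(B_X)\le\opt(4B_E)\le4\,\opt(B_E)$, and the first claim follows.

For the second claim, Theorem~\ref{ThmBanach}(a) lets us identify $\bR^n$ with a subspace $E$ of $X$ so that $\cK\subset B_E\subset2\cK$. Then $\lin(\cK)\le\lin(B_E)\le4\kappa(X,Z)\,\opt(2\cK)$, and \eqref{EqScale} concludes.
\end{proof}

\section{Sufficiency of Type 2 and Cotype 2}\label{SecSuf}

This section exhibits near-optimal regularization maps. We first handle general observations and errors, and then specialize to denoising.

\subsection{Arbitrary observations}

Fix $\La$ and $Q$. The set $\{(\La f,Qf):f\in B_X\}$ is finite dimensional, bounded, symmetric, and convex. We can therefore pick $f_1,\dots,f_n\in B_X$ so that it lies in twice the convex hull of the points $\pm(\La f_j,Qf_j)$. The regularization parameter is a vector $\tau\in\bR_+^n$ with $\sum_j\tau_j=1$. We put
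$$
U_\tau c=\frac1{8T_2(X)}\sum_{j=1}^n\sqrt{\tau_j}\,c_jf_j,
\qquad
\Delta_\tau(y)=QU_\tau\Big(\underset{c\in\bR^n}{\rm argmin}\ |c|^2+|\La U_\tau c-y|^2\Big).
$$
With $B=\La U_\tau$, we have $\Delta_\tau=QU_\tau(\Id+B^*B)^{-1}B^*$. So $\Delta_\tau$ is linear and depends continuously on $\tau$.

\begin{thm}\label{ThmSuf}
Suppose that $X$ has type 2 and $Z$ has cotype 2. There is a parameter $\tau$ for which the biases $b_j(\tau)=\|Qf_j-\Delta_\tau\La f_j\|$ are equalized, in the sense that
\begin{equation}\label{EqEqual}
\max_jb_j(\tau)=\sum_j\tau_jb_j(\tau).
\end{equation}
Any such parameter satisfies $\gwce(\Delta_\tau)\le272\,T_2(X)\,C_2(Z)\,\opt(B_X)$.
\end{thm}

The proof needs one lemma, which holds for every value of the parameter.

\begin{lem}\label{LemBayes}
For all $\tau$, one has $\ell(\Delta_\tau)\le16\,\opt(B_X)$ and $\sum_j\tau_jb_j(\tau)\le128\,T_2(X)C_2(Z)\,\opt(B_X)$.
\end{lem}

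\begin{proof}
Let $\Delta$ be a recovery map with $\gwce(\Delta)<r$. Draw $f=U_\tau g'$ at random and set $y=\La f+g$. By type 2, $\bE\|f\|\le1/8$. Two applications of Markov's inequality give
$$
\bP(\|Qf-\Delta(y)\|>8r)\le\bP(f\notin B_X)+\tfrac18\le\tfrac14 .
$$
Since $\Delta_\tau(y)=\bE[Qf\,|\,y]$, the centered Gaussian vector
$$
\xi=Qf-\Delta_\tau(y)=(Q-\Delta_\tau\La)U_\tau g'-\Delta_\tau g
$$
is independent of $y$. With $w=\Delta_\tau(y)-\Delta(y)$, both $w+\xi$ and $w-\xi$ have the law of $Qf-\Delta(y)$. From $\|\xi\|\le\max_\pm\|w\pm\xi\|$, we get $\bP(\|\xi\|>8r)\le1/2$, so $\bE\|\xi\|\le16r$ by Theorem~\ref{ThmGauss}(b). The two summands of $\xi$ are independent and centered. Thus $\ell(\Delta_\tau)\le16r$ and $\ell((Q-\Delta_\tau\La)U_\tau)\le16r$. By cotype 2, the latter implies
$$
\sum_j\tau_jb_j(\tau)\le\Big(\sum_j\tau_jb_j(\tau)^2\Big)^{1/2}\le8T_2(X)\,C_2(Z)\,16r .
$$
It remains to let $r$ decrease to $\opt(B_X)$.
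\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmSuf}]
We argue as in \citep{Nash}. Put $e_j=(b_j(\tau)-\sum_i\tau_ib_i(\tau))_+$. By Brouwer's theorem, the map $\tau\mapsto(\tau+e)/(1+\sum_ie_i)$ has a fixed point in the simplex. At this point, $e_j=\tau_j\sum_ie_i$ for all $j$. Some $j$ with $\tau_j>0$ has $e_j=0$, so all the $e_i$ vanish, which is \eqref{EqEqual}. By the choice of the $f_j$, we have $\bias(\Delta_\tau)\le2\max_jb_j(\tau)$. Lemma~\ref{LemBayes} and \eqref{EqLin} now give the factor $256\,T_2(X)C_2(Z)+16$. Finally, $T_2(X)C_2(Z)\ge1$, as seen on families with one element.
\end{proof}

\subsection{Direct observations}

Let $\cK\subset\bR^d$ be the unit ball of a normed space $X$, let $y=f+\sigma g$, and let $\mathcal R$ be the minimax mean squared Euclidean error for estimating $f\in\cK$. Denote by $d_k(\cK)$ the Euclidean Kolmogorov width of order $k$. The best orthogonal projection of rank $k$ has mean squared error $\sigma^2k+d_k(\cK)^2$.

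\begin{cor}\label{CorProj}
With an absolute constant $c$, one has $\min_k\{\sigma^2k+d_k(\cK)^2\}\le c\,T_2(X)^2\,\mathcal R$.
\end{cor}

\begin{proof}
Euclidean spaces have $C_2=\sqrt{\pi/2}$. Theorem~\ref{ThmSuf} and \eqref{EqLin} thus provide a matrix $A$ with $\sup_{f\in\cK}|f-Af|\le r$ and $\sigma\|A\|_F\le\sqrt{\pi/2}\,r$, where $r=272\sqrt{\pi/2}\,T_2(X)\,\mathcal R^{1/2}$. The number $k$ of singular values of $A$ above $1/2$ obeys $\sigma^2k\le2\pi r^2$. Write $A=A_1+A_2$, where $A_1$ has rank $k$ and $\|A_2\|\le1/2$. The identity
$$
f=(\Id-A_2)^{-1}A_1f+(\Id-A_2)^{-1}(f-Af)
$$
shows that $d_k(\cK)\le2r$.
\end{proof}

\begin{rk}
This is the inequality conjectured by \citet{Ney}, whose type constant dominates ours. For a body $\{f:\|Mf\|_p\le1\}$, where $M$ has $s$ rows and $p\ge2$, the factor is at most a constant times $\min\{p,\log(1+s)\}$. This covers Conjecture 7.1 of \citet{JZ}, in the form reported by Neykov, which asks for a factor of order $\log s$.
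\end{rk}

\section{Necessity of Type 2 and Cotype 2}\label{SecNec}

This section proves the converse. The first two subsections deal with the error norm and use only ellipsoidal models. The third one deals with the model norm.

\subsection{Error norms without finite cotype}

\begin{thm}\label{ThmFinite}
If \eqref{EqEll} holds for some $\kappa'<\infty$, then $Z$ has finite cotype.
\end{thm}

The obstruction lives on a tree. The noise accumulates along a branch that it selects itself. A nonlinear map can find the few branches that carry signal and ignore the others, but a linear map cannot.

\begin{lem}\label{LemTree}
For every integer $L\ge2$, there are a centered ellipsoid $\cK\subset\bR^n$ and a linear map $Q:\bR^n\to\ell_\infty^k$ such that, with $\La=\Id$, one has $\lin(\cK)\ge L/3$ and $\opt(\cK)\le6$.
\end{lem}

\begin{proof}
For $s=1,\dots,L$, define recursively $M_s=2^{d_1+\dots+d_{s-1}}$ and $d_s=16L^7M_s$. A node of level $s$ is a word $u=(\eps_1,\dots,\eps_{s-1})$ with $\eps_r\in\{\pm1\}^{d_r}$. There are $M_s$ such nodes, and we write $d_u=d_s$ for them. A branch is a word $\eps=(\eps_1,\dots,\eps_L)$, and it visits the nodes $u_s=(\eps_1,\dots,\eps_{s-1})$. On $\bR^n=\bigoplus_u\bR^{d_u}$, consider
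$$
\cK=\Big\{f:\sum_u\frac{|f_u|^2}{d_u}\le L\Big\},
\qquad
(Qf)_\eps=\sum_{s=1}^L\frac{\langle\eps_s,f_{u_s}\rangle}{d_s}.
$$
By the Cauchy--Schwarz inequality, $\|Qf\|_\infty\le L$ on $\cK$.

{\em Linear maps.} Let $I$ be the almost surely unique branch with $\eps_s={\rm sgn}(g_{u_s})$ for all $s$. The vector $x^\eps=\bE[g\,|\,I=\eps]$ has blocks $\sqrt{2/\pi}\,\eps_s$ at the nodes $u_s$ and zero blocks elsewhere. Thus $x^\eps\in\cK$ and $(Qx^\eps)_\eps=\sqrt{2/\pi}\,L$. Any linear $\Delta$ satisfies
$$
\ell(\Delta)\ge\bE[(\Delta g)_I]=\bE[(\Delta x^I)_I]\ge\sqrt{2/\pi}\,L-\bias(\Delta),
$$
so $\gwce(\Delta)\ge L/3$ by \eqref{EqLin}.

{\em A nonlinear map.} Call a node $u$ detected if $|y_u|^2/d_u\ge1+2/L^2$. For a branch $\eps$, let $s^*$ be the last level at which it visits a detected node, with $s^*=0$ if there is none. Define $\Delta(y)_\eps$ as the point of $[-L,L]$ closest to $\sum_{s\le s^*}\langle\eps_s,y_{u_s}\rangle/d_s$.

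Fix $f\in\cK$ and call $u$ heavy if $|f_u|^2/d_u\ge1/L^2$. There are at most $L^3$ heavy nodes. Let $\Omega$ be the event on which
\begin{enumerate}
\item[(i)] $\big|\,|y_u|^2/d_u-1-|f_u|^2/d_u\big|<1/L^2$ and $|g_u|^2/d_u\le4$ for every node $u$;
\item[(ii)] $\big|\sum_{r<s}\langle\eps_r,g_{u_r}\rangle/d_r\big|\le1$ for every heavy node $(\eps_1,\dots,\eps_{s-1})$.
\end{enumerate}
The variances of $|y_u|^2/d_u$, of $|g_u|^2/d_u$, and of the sum in (ii) are at most $(2+4L)/d_u$, $2/d_u$, and $\sum_r1/d_r$. Chebyshev's inequality therefore gives
$$
\bP(\Omega^c)\le\sum_{s=1}^L\frac{M_s}{d_s}\big((2+4L)L^4+1+L^3\big)\le8L^5\sum_{s=1}^L\frac{M_s}{d_s}=\frac1{2L}.
$$
On $\Omega$, detected nodes are heavy, and undetected nodes satisfy $|f_u|^2/d_u\le3/L^2$. Along any branch, the levels before $s^*$ then contribute at most $1$ to the error, by (ii). The level $s^*$ contributes at most $2$, by (i). The later levels contribute at most $L\cdot\sqrt3/L$. So $\|Qf-\Delta(y)\|_\infty\le5$ on $\Omega$. The error never exceeds $2L$, hence $\gwce(\Delta)\le6$.
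\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmFinite}]
If $Z$ does not have finite cotype, then it contains every $\ell_\infty^k$, via a map $J$, by Theorem~\ref{ThmBanach}(b). Extending the coordinates of $J^{-1}$ by the Hahn--Banach theorem gives $P:Z\to\ell_\infty^k$ with $\|P\|\le1$ and $PJ=\Id$. For the quantity of interest $JQ$, with $Q$ as in Lemma~\ref{LemTree}, we obtain $\lin(\cK)\ge L/3$ and $\opt(\cK)\le12$. This contradicts \eqref{EqEll} when $L$ is large.
\end{proof}

\subsection{Error norms with finite cotype}

\begin{thm}\label{ThmCotype}
If \eqref{EqEll} holds for some $\kappa'<\infty$, then $Z$ has cotype 2.
\end{thm}

In view of Theorem~\ref{ThmFinite}, we assume throughout this subsection that $Z$ has finite cotype. The required nonlinear recovery map will come from the following splitting of the norm.

\begin{prop}\label{PropSplit}
For every $\delta>0$, there is a constant $M$, depending only on $\delta$ and $Z$, with the following property. For every $n$ and every linear $v:\bR^n\to Z$ with $\ell(v)=1$, there are a seminorm $\nu$ on $\bR^n$ and a positive definite matrix $S$ such that
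$$
\|vz\|\le\nu(z)+\langle Sz,z\rangle^{1/2}\quad\mbox{for all }z\in\bR^n,
\qquad\bE\,\nu(g)\le\delta,\qquad\tr S\le M^2 .
$$
\end{prop}

Two lemmas lead to this proposition. Both say that a random vector with small covariance is small in $Z$, provided it is suitably dominated by $g$. The first one treats mixtures of Gaussian vectors.

\begin{lem}\label{LemMix}
There are $c_Z,\alpha>0$, depending only on $Z$, such that
$$
\bE\|v\Gamma^{1/2}g\|\le c_Z\,\eta^\alpha\,\ell(v)
$$
for every linear $v:\bR^n\to Z$, every $\eta>0$, and every random matrix $\Gamma$ independent of $g$ with $0\preceq\Gamma\preceq\Id$ and $\bE\Gamma\preceq\eta\,\Id$.
\end{lem}

\begin{proof}
Fix $v$ with $\ell(v)=1$ and let $\varphi(\eta)$ be the supremum of the left-hand side over the admissible $\Gamma$. We have $\varphi(\eta)\le1$ by Theorem~\ref{ThmGauss}(a), and also $\varphi(\eta)\le\|v\|\sqrt{n\eta}$. Choose an integer $N\ge4$ with $2C_qN^{-1/q}\le1/8$.

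Take independent copies $(\Gamma_i,\xi_i)$, $i=1,\dots,N$, of $(\Gamma,\Gamma^{1/2}g)$. Starting from $G_0=0$, let $\Pi_i$ be the spectral projector of $G_{i-1}$ for the interval $(1,\infty)$, and set
$$
G_i=G_{i-1}+(\Id-\Pi_i)\Gamma_i(\Id-\Pi_i),
\qquad
H=\sum_{i=1}^N\Pi_i\Gamma_i\Pi_i .
$$
The matrix $G_i$ commutes with $\Pi_i$. It agrees with $G_{i-1}$ on the range of $\Pi_i$ and is at most $2\,\Id$ on its kernel. By induction, $G_N\preceq2\,\Id$. Since $\Gamma_i$ is independent of $\Pi_i$, we also have $\bE G_i\preceq i\eta\,\Id$. From $\Pi_i\preceq G_{i-1}$, it follows that
$$
\bE H\preceq\eta\sum_i\bE\Pi_i\preceq N^2\eta^2\,\Id,\qquad\mbox{while}\qquad H\preceq N\,\Id .
$$
Conditionally on the $\Gamma_i$, the sums $\sum_i(\Id-\Pi_i)\xi_i$ and $\sum_i\Pi_i\xi_i$ are centered Gaussian vectors with covariances $G_N$ and $H$. Applying the definition of $\varphi$ to $G_N/2$ and to $H/N$, we obtain
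$$
\bE\Big\|v\sum_i\xi_i\Big\|\le\sqrt2\,\varphi(N\eta)+\sqrt N\,\varphi(N\eta^2).
$$
Together with \eqref{EqCot}, this gives
\begin{equation}\label{EqRec}
\varphi(\eta)\le\frac14\,\varphi(N\eta)+\frac{\sqrt N}8\,\varphi(N\eta^2).
\end{equation}
Define $\alpha\in(0,1/2]$ by $N^\alpha=2$. Our two preliminary bounds show that $D=\sup_{\eta>0}\varphi(\eta)/\eta^\alpha$ is finite. If $\eta^\alpha\le1/\sqrt N$, then \eqref{EqRec} yields $\varphi(\eta)\le D\eta^\alpha(1/2+\sqrt N\eta^\alpha/4)\le\frac34D\eta^\alpha$. Otherwise, $\varphi(\eta)\le1\le\sqrt N\eta^\alpha$. Hence $D\le\max\{3D/4,\sqrt N\}$, that is, $D\le\sqrt N$.
\end{proof}

The second lemma treats conditional means of a Gaussian vector.

\begin{lem}\label{LemMean}
For every $\delta>0$, there is $\eta>0$, depending only on $\delta$ and $Z$, with the following property. Let $p_1,\dots,p_k$ be positive log-concave functions on $\bR^n$ that sum to one. Let $I$ be a random index with $\bP(I=i\,|\,g)=p_i(g)$, and let $x=\bE[g\,|\,I]$. If $\bE[xx^*]\preceq\eta\,\Id$, then $\bE\|vx\|\le\delta\,\ell(v)$ for every linear $v:\bR^n\to Z$.
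\end{lem}

\begin{proof}
Let $b$ be a standard Gaussian vector independent of $I$. By Theorem~\ref{ThmGauss}(d), the law of $g$ given $I=i$ is that of $F_i(b)$, where $0\preceq DF_i\preceq\Id$. In particular, $F_I(b)$ is a standard Gaussian vector. Put $A=\Id-DF_I(b)$, so that $0\preceq A^2\preceq A\preceq\Id$. The first part of Theorem~\ref{ThmGauss}(c) gives
$$
\Id-\bE[xx^*]=\bE\,{\rm Cov}(g\,|\,I)\preceq\bE[DF_I(b)^2]\preceq\bE[DF_I(b)],
$$
and therefore $\bE[A^2]\preceq\bE A\preceq\eta\,\Id$.

Given $I$, the vector $b-F_I(b)$ has mean $-x$, and its Jacobian matrix as a function of $b$ is $A$. The second part of Theorem~\ref{ThmGauss}(c), followed by Lemma~\ref{LemMix} with $\Gamma=A^2$, shows that
$$
\bE\|v(x+b-F_I(b))\|\le\frac\pi2\,\bE\|vAg'\|\le\omega\,\ell(v),\qquad\omega:=\frac\pi2\,c_Z\,\eta^\alpha .
$$
Since $F_I(b)$ and $b$ have the same law, we deduce that
$$
\bE\|v(z+x+b)\|\le\bE\|v(z+b)\|+\omega\,\ell(v)\qquad\mbox{for every }z\in\bR^n .
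$$
Let $x^{(1)},\dots,x^{(N)}$ be independent copies of $x$, independent of $b$. Jensen's inequality and $N$ uses of the last display give
$$
\bE\Big\|v\sum_jx^{(j)}\Big\|\le\bE\Big\|v\Big(\sum_jx^{(j)}+b\Big)\Big\|\le(1+N\omega)\,\ell(v).
$$
As $x$ is centered, \eqref{EqCot} implies $\bE\|vx\|\le2C_qN^{-1/q}(1+N\omega)\,\ell(v)$. It now suffices to choose $N$ with $4C_qN^{-1/q}\le\delta$ and then $\eta$ with $N\omega\le1$.
\end{proof}

We derive the splitting from a convex program whose optimality conditions produce the setting of Lemma~\ref{LemMean}.

\begin{proof}[Proof of Proposition \ref{PropSplit}]
Choose $t_1,\dots,t_k\in v^*(B_{Z^*})$ such that
$$
\max_i\langle t_i,z\rangle\le\|vz\|\le2\max_i\langle t_i,z\rangle\qquad\mbox{for all }z\in\bR^n .
$$
Let $\eta$ be given by Lemma~\ref{LemMean} for $\delta/4$. Define $\la>0$ by $3^{1/3}\la^{2/3}=\eta$ and take $\beta>0$ with $\beta^{-1}\log k\le\delta/4$. For $a,w\in(\bR^n)^k$, put
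\begin{align*}
\Phi(a)&=\frac1\beta\,\bE\log\sum_ie^{\beta\langle a_i,g\rangle},\\
\rho(w)&=\inf\Big\{\sum_j|\theta_j|:\ w_i=\sum_js_{ij}\theta_j\mbox{ for all }i,\mbox{ with }\theta_j\in\bR^n,\ |s_{ij}|\le1\Big\},
\end{align*}
the sums over $j$ being finite. The function $\rho$ is a norm. The function $\Phi$ is smooth and convex, and $\Phi(a)\ge\bE\max_i\langle a_i,g\rangle\ge0$. So there is a solution $w$ to
$$
\underset{w}{\rm minimize}\quad\Phi(t-w)+\la\,\rho(w).
$$
Set $a=t-w$ and $p_i(z)=e^{\beta\langle a_i,z\rangle}/\sum_le^{\beta\langle a_l,z\rangle}$. These functions are positive and log-concave, and they sum to one. Let $I$ and $x$ be as in Lemma~\ref{LemMean}. The derivative of $\Phi$ at $a$ in a direction $w'$ is $\sum_i\bE[p_i(g)\langle w_i',g\rangle]=\bE\langle w'_I,x\rangle$. The optimality of $w$ thus reads
\begin{equation}\label{EqKKT}
\bE\langle w'_I,x\rangle\le\la\,\rho(w')\quad\mbox{for all }w',\qquad\mbox{with equality for }w'=w .
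\end{equation}

Let $\theta$ be a unit vector. Since $x$ is a function of $I$, we can choose $w'_i=\pm\theta$ so that $\langle w'_I,x\rangle=|\langle\theta,x\rangle|$. Then \eqref{EqKKT} gives $\bE|\langle\theta,x\rangle|\le\la$. Jensen's inequality gives $\bE\langle\theta,x\rangle^4\le3$. By H\"older's inequality, $\bE\langle\theta,x\rangle^2\le\la^{2/3}3^{1/3}=\eta$. Hence Lemma~\ref{LemMean} applies, and $\bE\|vx\|\le\delta/4$.

Next, we have the identity $\log\sum_ie^{\beta\langle a_i,z\rangle}=\beta\sum_ip_i(z)\langle a_i,z\rangle-\sum_ip_i(z)\log p_i(z)$. The entropy term is at most $\log k$, so $\Phi(a)\le\bE\langle a_I,x\rangle+\delta/4$. Adding the equality case of \eqref{EqKKT}, we arrive at
$$
\Phi(a)+\la\,\rho(w)\le\bE\langle t_I,x\rangle+\frac\delta4\le\bE\|vx\|+\frac\delta4\le\frac\delta2 .
$$
It follows that the seminorm $\nu(z)=\max_i\langle a_i,z\rangle-\min_i\langle a_i,z\rangle$ satisfies $\bE\,\nu(g)\le2\Phi(a)\le\delta$. It also follows that $w$ has a representation by nonzero vectors $\theta_j$ with $s:=\sum_j|\theta_j|\le\delta/\la$. We then have $\|vz\|\le2\max_i\langle a_i,z\rangle+2\sum_j|\langle\theta_j,z\rangle|$. Averaging over $z$ and $-z$ and using the Cauchy--Schwarz inequality, we obtain
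$$
\|vz\|\le\nu(z)+\langle Sz,z\rangle^{1/2},
\qquad
S=4s\sum_j\frac{\theta_j\theta_j^*}{|\theta_j|}+\frac{\delta^2}{n\la^2}\,\Id .
$$
Finally, $\tr S\le5\delta^2/\la^2$, which depends only on $\delta$ and $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmCotype}]
Let $(e_j)$ be the canonical basis of $\bR^n$. Denote by $C^{(n)}$ the supremum of $(\sum_j\|ve_j\|^2)^{1/2}$ over the linear maps $v:\bR^n\to Z$ with $\ell(v)=1$. This number is finite, because $\|ve_j\|\le\sqrt{\pi/2}\,\ell(v)$, and $C_2(Z)=\sup_nC^{(n)}$.

Take $\delta=1/(10\kappa')$. Given $v$ with $\ell(v)=1$, let $\nu$, $S$, and $M$ be as in Proposition~\ref{PropSplit}. Consider the problem with
$$
\cK=\{f\in\bR^n:\langle Sf,f\rangle\le\delta^2\},\qquad\La=\Id,\qquad Q=v .
$$
Let $\widehat f\in\cK$ be a measurably chosen minimizer of $\nu(y-\widehat f)$. For $f\in\cK$, we have $\nu(f-\widehat f)\le2\nu(g)$, hence $\|v(f-\widehat f)\|\le2\nu(g)+2\delta$. This shows that $\opt(\cK)\le4\delta$.

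By \eqref{EqEll}, some linear map $\Delta$ has $\gwce(\Delta)\le5\kappa'\delta=1/2$. So $\bias(\Delta)\le1/2$ and $\ell(\Delta)\le1/2$. Testing the bias on $\delta e_j/\sqrt{S_{jj}}\in\cK$ gives $\|(v-\Delta)e_j\|\le\sqrt{S_{jj}}/(2\delta)$. Consequently,
$$
\Big(\sum_j\|ve_j\|^2\Big)^{1/2}\le\frac{(\tr S)^{1/2}}{2\delta}+\Big(\sum_j\|\Delta e_j\|^2\Big)^{1/2}\le\frac M{2\delta}+\frac{C^{(n)}}2 .
$$
Taking the supremum over $v$ yields $C^{(n)}\le M/\delta$, a bound independent of $n$.
\end{proof}

\subsection{Model norms}

\begin{thm}\label{ThmType}
Let $Z$ be infinite dimensional with cotype 2. If $\kappa(X,Z)<\infty$, then $X$ has type~2.
\end{thm}

Here the nonlinear competitor is constrained least squares, in a metric adapted to the problem. It reveals the cotype of the dual space.

\begin{lem}\label{LemDual}
Let $Z$ be infinite dimensional with cotype 2. Every finite-dimensional normed space $E\ne\{0\}$ satisfies
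$$
C_2(E^*)\le8\,(1+C_2(Z))^2\,\kappa(E,Z)^2 .
$$
\end{lem}

\begin{proof}
Given $\phi_1,\dots,\phi_n\in E^*$, choose $x_1,\dots,x_n\in E$ with $\sum_j\|x_j\|^2\le1$ and $\sum_j\phi_j(x_j)=(\sum_j\|\phi_j\|^2)^{1/2}$. Define $Yf=(\phi_j(f))_{j\le n}$ and $Uc=\sum_jc_jx_j$. Write $YU=AO$, with $A\succeq0$ and $O$ orthogonal. Then
\begin{equation}\label{EqTr}
\tr A\ge\tr(YU)=\Big(\sum_j\|\phi_j\|^2\Big)^{1/2}.
\end{equation}
Let $A^+$ be the pseudoinverse of $A$ and let $P=AA^+$ be the orthogonal projector onto its range. By Theorem~\ref{ThmBanach}(a), $Z$ contains $\ell_2^n$ via some map $J$. Consider the problem on $B_E$ with
$$
\La=A^+Y,\qquad Q=JA^{1/2}\La .
$$

Since $\La U=PO$, we have $\sum_j\|Qx_j\|^2\ge\|A^{1/2}PO\|_F^2=\tr A$. For a linear map $\Delta$, the triangle inequality and cotype 2 give
$$
(\tr A)^{1/2}\le\bias(\Delta)+C_2(Z)\,\ell(\Delta\La U)\le(1+C_2(Z))\,\gwce(\Delta),
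$$
where the last step uses Theorem~\ref{ThmGauss}(a) and \eqref{EqLin}.

On the other hand, let $A^{1/2}\La\widehat f$, with $\widehat f\in B_E$, be the Euclidean projection of $A^{1/2}y$ onto the compact convex set $A^{1/2}\La(B_E)$. For $f\in B_E$, the variational inequality of the projection gives
$$
|A^{1/2}\La(\widehat f-f)|^2\le\langle A^{1/2}g,A^{1/2}\La(\widehat f-f)\rangle=\langle Pg,Y(\widehat f-f)\rangle\le2\|Y^*Pg\|_{E^*}.
$$
The estimate $Q\widehat f$ thus shows that $\opt(B_E)\le2(2\ell(Y^*))^{1/2}$. Comparing the two bounds, we obtain $\tr A\le8(1+C_2(Z))^2\kappa(E,Z)^2\,\ell(Y^*)$. Since $\ell(Y^*)=\bE\|\sum_jg_j\phi_j\|$, the claim follows from \eqref{EqTr}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmType}]
By Proposition~\ref{PropSub} and Lemma~\ref{LemDual}, there is a constant $C$ with $C_2(E^*)\le C$ for all finite-dimensional subspaces $E$ of $X$. Since $C_2(\ell_\infty^k)\ge\sqrt k/\bE\max_{j\le k}|g_j|$ tends to infinity, $X$ cannot contain every $\ell_1^k$. So Theorem~\ref{ThmBanach}(c) applies.

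Let $x_1,\dots,x_n\in X$ and let $E$ be their span. Choose $\phi$ in the unit ball of $L_2(\bR^n;E^*)$ with $\bE\langle\phi(g),\sum_jg_jx_j\rangle=\bE\|\sum_jg_jx_j\|$, and set $\phi_j=\bE[g_j\phi(g)]$. The Gaussian projection on $L_2(\bR^n;E^*)$ is the adjoint of the one on $L_2(\bR^n;E)$. Thus $\bE\|\sum_jg_j\phi_j\|\le K(X)$, and
$$
\bE\Big\|\sum_jg_jx_j\Big\|=\sum_j\phi_j(x_j)\le\Big(\sum_j\|\phi_j\|^2\Big)^{1/2}\Big(\sum_j\|x_j\|^2\Big)^{1/2}\le C\,K(X)\Big(\sum_j\|x_j\|^2\Big)^{1/2}.
$$
This is the type 2 inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Sufficiency is Theorem~\ref{ThmSuf}. Conversely, suppose that $\kappa(X,Z)<\infty$. Since $X$ is infinite dimensional, Proposition~\ref{PropSub} gives \eqref{EqEll}, so $Z$ has cotype 2 by Theorem~\ref{ThmCotype}. Since $Z$ is infinite dimensional, $X$ has type 2 by Theorem~\ref{ThmType}.
\end{proof}

\begin{rk}
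For a space $X$ of dimension $d$, one has $K(X)\le c\log(1+d)$, see \citep[Chapter 2]{Pis89}. The last argument, with Lemma~\ref{LemDual} and Theorem~\ref{ThmSuf}, then gives a quantitative version for Euclidean errors:
$$
c_1\,\sqrt{\frac{T_2(X)}{\log(1+d)}}\le\kappa(X,\ell_2)\le c_2\,T_2(X),
$$
with absolute constants $c_1,c_2>0$. We have not determined the best possible lower bound.
\end{rk}

\section*{Appendix}

We record two complements. The first connects item {\bf S} with the setting of \citet{FL}, and the second explains the assumption on dimensions in Theorem~\ref{ThmMain}.

\paragraph{Approximability models and mixed errors.}
Let $\cV$ be a finite-dimensional subspace of a space $X$ of type 2, and let $Z$ have cotype 2. Consider the model $\{f\in X:{\rm dist}(f,\cV)\le\eps\}$ and the data $y=\La f+e+g$, where $|e|\le\eta$. The worst case is taken over both $f$ and $e$. Then linear maps are optimal up to the factor $272\,(T_2(X)+2)\,C_2(Z)$.

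To see this, we may assume that the optimal error is finite. Give $\cV$ a Euclidean norm and equip $X\times\cV\times\bR^m$ with the maximum of the three norms. The type 2 constant of this space is at most $T_2(X)+2$. For $R>0$, apply Theorem~\ref{ThmSuf} to the observation map $(h,u,e')\mapsto\La(\eps h+Ru)+\eta e'$ and the quantity of interest $Q(\eps h+Ru)$. These problems increase with $R$ and exhaust the original one. The resulting linear maps take values in the range of $Q$, and they are uniformly bounded by \eqref{EqLin}. Any of their cluster points as $R\to\infty$ satisfies the announced estimate.

\paragraph{Finite-dimensional spaces.}
If $Z$ is finite dimensional, then $\kappa(X,Z)<\infty$ for every $X$, by applying the theorem of \citet{Don} to each coordinate. If $X$ is finite dimensional, then $\kappa(X,Z)<\infty$ for every $Z$. Indeed, the proof of Theorem~\ref{ThmSuf} uses cotype only on the range of $Q$, whose cotype 2 constant is bounded in terms of $\dim X$. Together with Theorem~\ref{ThmMain}, these two facts decide the finiteness of $\kappa(X,Z)$ for every pair of Banach spaces.

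\end{document}
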